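\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\msc}{\mathrm{sc}}

\begin{document}

\title{The Frobenius--Schur indicators of finite reductive groups}
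\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a formula for the Frobenius--Schur indicator of every irreducible complex character of a connected reductive group over a finite field, in terms of its Jordan decomposition. There is no restriction on the type, the center, or the characteristic. It follows that $E_6(q)$ and the simple group $E_7(q)$ have no character with indicator $-1$, and that ${^2E_6}(q)$ has exactly $q+1$ such characters for $q$ even and $q+2$ for $q$ odd. We prove the rule for $E_7(q)_{\msc}$ predicted by Trefethen and Vinroot, find all indicators of the finite unitary groups, and list the finite simple groups of Lie type which have a character with indicator $-1$.
\\
\\
\noindent 2020 {\it Mathematics Subject Classification:} 20C33, 20C15, 20C08
\end{abstract}

\section{Introduction}

The Frobenius--Schur indicator $\ep(\chi)$ of an irreducible character $\chi$ of a finite group is $1$, $-1$, or $0$ according as the representation is orthogonal, symplectic, or not self-dual. For groups of Lie type, indicators have been found one family at a time. They are known for unipotent characters by work of Lusztig \cite{Lu02}, Ohmori \cite{Oh96}, and Geck \cite{Ge03}, and, when the center is connected, for regular and semisimple characters by work of Prasad \cite{Pr98} and Vinroot \cite{Vi10}. Symplectic, orthogonal, and special linear groups are treated in \cite{Go85, Vi20, Tu01, KTV}.

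For the exceptional groups, the strongest previous result we know of is that of Trefethen and Vinroot \cite{TV}. By comparing character degree sums with numbers of involutions, they showed that $F_4(q)$, $E_7(q)_{\ad}$, and $E_8(q)$ have no character with indicator $-1$, and that ${^2F_4}(q^2)$ has exactly one. They left open all groups of type $E_6$ and ${^2E_6}$, and the simple and simply connected groups of type $E_7$ with $q$ odd.

In this paper we solve the problem for all connected reductive groups $\bG$ over $\F_q$. Suppose the center is connected and $\chi$ has Jordan decomposition $(s,\psi)$. Then $\ep(\chi)=0$ unless $s$ is real, in which case
\[
\ep(\chi)=\omega_\chi(t_0^2)\,\ep_\sigma(\psi).
\]
Here $\omega_\chi$ is the central character, $t_0$ is a rational element on which all simple roots take the value $-1$, and $\ep_\sigma(\psi)$ is the indicator of $\psi$ twisted by the automorphism of the centralizer of $s$ which comes from inverting $s$. The last factor is given explicitly in Proposition \ref{Unip}. A version of the formula twisted by a linear character gives the indicators when the center is disconnected, and so also decides which characters are real-valued.

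After fixing notation in Section \ref{Prelim}, we compute the indicator of every Deligne--Lusztig character in Section \ref{DLSec}. The answer, Theorem \ref{DL}, is a character value of the involution module of Lusztig and Vogan \cite{LV} for the Weyl group of the centralizer of $s$. The untwisted case with $s=1$ is due to Lusztig and Vogan \cite[6.4]{LV} and Geck and Malle \cite{GM13}, who checked it type by type from the known indicators. Our proof is a point count in the style of Shintani descent \cite{DM85}. It leads to a module attached to the subfield symmetric spaces studied by Kawanaka \cite{Ka91}, closely related to the one constructed by Lusztig in \cite{Lu18}.

Deligne--Lusztig characters do not span the class functions, so this does not by itself determine the individual indicators. In Section \ref{AutSec} we show that the twisted indicators of unipotent characters are the signs of the coefficients of a single uniform function. This lets us apply the extremal argument of \cite{TV} inside one Lusztig series, even when both signs occur. The main results, Theorems \ref{Main} and \ref{General}, follow in Section \ref{MainSec}, where we apply them to unitary groups and to groups whose Weyl group contains $-1$. In Section \ref{ExcSec} we settle the cases left open in \cite{TV}. In Section \ref{SimpleSec} we determine the simple groups of Lie type with a symplectic irreducible representation, including the orthogonal groups left open in \cite{KTV}. Section \ref{RemSec} contains some remarks, and a table of degrees is given in the Appendix.

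\section{Preliminaries}\label{Prelim}

\subsection{Twisted indicators}

Let $G$ be a finite group, $\tau$ an automorphism with $\tau^2=1$, and $\lambda$ a linear character. For a class function $f$, put
\[
\ep_\tau(f)=\frac1{|G|}\sum_{g\in G}f(g\tau(g)),\qquad
\ep^\lambda(f)=\frac1{|G|}\sum_{g\in G}f(g^2)\lambda(g).
\]
Both equal $\ep(f)$ when the twist is trivial, and both take values in $\{0,\pm1\}$ on $\Irr(G)$. For $\chi\in\Irr(G)$, we have $\ep_\tau(\chi)\neq0$ exactly when $\chi\circ\tau=\bar\chi$ \cite{KM90}, and we then call $\chi$ {\em $\tau$-real}. We have $\ep^\lambda(\chi)\ne0$ exactly when $\lambda\chi=\bar\chi$. In that case the representation carries a nondegenerate bilinear form with
\begin{equation}\label{Form}
(gv,gv')=\lambda(g)^{-1}(v,v'),\qquad (v,v')=\ep^\lambda(\chi)\,(v',v).
\end{equation}

\subsection{Reductive groups}

Let $\bG$ be a connected reductive group over $\overline\F_p$, with Frobenius map $F$ defining an $\F_q$-structure. Fix an $F$-stable Borel subgroup $\bB=\bT\bU$ with $\bT$ an $F$-stable maximal torus. Let $\Phi\supset\Phi^+$ be the roots and positive roots, and $W$ the Weyl group, with length function $l$ and longest element $w_0$. An $F$-stable pinning gives representatives $\dot w$ which are multiplicative when lengths add and are permuted by $F$. For a simple reflection $r$ with root $\alpha$ we have $\dot r^2=\alpha^\vee(-1)$.

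Let $(\bG^*,F^*)$ be a dual group. We identify the dual torus $\bT^*$ with the union of the groups $\Irr(\bT^{F^n})$ along the norm maps, and let $W$ and $F$ act on it by transport of structure. If $wF$ fixes $s\in\bT^*$, then $s$ determines a character of $\bT^{wF}$, and hence a Deligne--Lusztig character $R_w(s)$ of $\bG^F$.

Let $\Phi_s$ be the set of roots $\alpha$ with $s\circ\alpha^\vee=1$, let $\Phi_s^+=\Phi_s\cap\Phi^+$, and let $W_s$ be the Weyl group of $\Phi_s$, with length function $l_s$. Suppose $Z(\bG)$ is connected. Then $W_s$ is the stabilizer of $s$ in $W$ \cite[5.13]{DL}. If the orbit $Ws$ is $F$-stable, there is thus a unique $w_1\in W$ such that $\gamma=w_1F$ fixes $s$ and preserves $\Phi_s^+$. By \cite[10.7]{DL},
\begin{equation}\label{Semisimple}
\rho_s=\frac1{|W_s|}\sum_{w\in W_s}R_{ww_1}(s)
\end{equation}
is, up to sign, an irreducible character, and it depends only on $Ws$.

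\subsection{Jordan decomposition of characters}\label{JD}

Assume $Z(\bG)$ is connected. For semisimple $s\in\bG^{*F^*}$, the group $C_{\bG^*}(s)$ is connected. Let $\bH$ be its adjoint quotient, whose Frobenius map we again write as $F$. The two groups have the same unipotent characters. We use the Jordan decomposition of Lusztig \cite{Lu84} as normalized by Digne and Michel \cite[Theorem 7.1]{DM90}. It labels $\Irr(\bG^F)$ by the $\bG^{*F^*}$-classes of pairs $(s,\psi)$, with $\psi$ a unipotent character of $\bH^F$. Writing $\chi_{s,\psi}$ for the character with this label, we have:
\begin{itemize}
\item[(J1)] The bijection $\psi\mapsto\chi_{s,\psi}$, extended linearly, takes the unipotent Deligne--Lusztig characters of $\bH^F$ to the corresponding Deligne--Lusztig characters in the series of $s$, up to a sign depending only on $s$.
\item[(J2)] $\hat z\chi_{s,\psi}=\chi_{sz,\psi}$ for $z\in Z(\bG^*)^{F^*}$, where $\hat z$ is the linear character dual to $z$.
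\item[(J3)] $\overline{\chi_{s,\psi}}=\chi_{s^{-1},\bar\psi}$ \cite[Theorem 4.1]{SV15}.
\end{itemize}
In particular $\chi_{s,1}=\pm\rho_s$, and $\chi_{s,\St}$ is the regular character of the series. All characters of the series have the same central character.

Suppose $sz$ is conjugate to $s^{-1}$. Since centralizers are connected, there is $g\in\bG^{*F^*}$ with $g(sz)g^{-1}=s^{-1}$. Then $g$ normalizes $C_{\bG^*}(s)$ and $g^2$ lies in it. Up to conjugation by an element of $\bH^F$, the element $g$ therefore acts on $\bH$ as an automorphism $\sigma=\sigma_{s,z}$ which preserves an $F$-stable pinning, commutes with $F$, and satisfies $\sigma^2=1$. By (J2) and (J3),
\begin{equation}\label{Reality}
\ep^{\hat z}(\chi_{s,\psi})\neq0\iff sz\text{ is conjugate to }s^{-1}\text{ and }\psi\text{ is }\sigma_{s,z}\text{-real}.
\end{equation}

\subsection{The involution module}

Let $W'$ be a Weyl group with commuting diagram automorphisms $\sigma$ and $\gamma$, where $\sigma^2=1$. Let $\cI$ be the set of $x\in W'\sigma$ with $x^2=1$. For a simple reflection $t$ with root $\beta$, put $t\star x=txt$ if $x\beta\ne\pm\beta$, and $t\star x=tx$ otherwise. For a parameter $u$, put
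\[
n(t,x)=\begin{cases}1&\text{if }0<x\beta\neq\beta,\\ u^2&\text{if }0>x\beta\neq-\beta,\\ u+1&\text{if }x\beta=\beta,\\ u^2-u&\text{if }x\beta=-\beta.\end{cases}
\]
By \cite{LV, Lu12}, the formula
\begin{equation}\label{LVformula}
(A_t+1)a_x=n(t,x)(a_x+a_{t\star x})
\end{equation}
defines an action of the Hecke algebra of $W'$ with parameter $u^2$ on the space with basis $(a_x)_{x\in\cI}$. Setting $u=1$ and $\gamma a_x=a_{\gamma x\gamma^{-1}}$, we get a rational representation of $W'\rtimes\langle\gamma\rangle$. We denote its character by $\mu_\sigma$. Any $x\neq\sigma$ is shortened by some move $x\mapsto t\star x$, so these moves connect $\cI$.

\section{Deligne--Lusztig characters}\label{DLSec}

In this section $Z(\bG)$ is connected, and $\tau$ is an automorphism of $\bG$ with $\tau^2=1$ which commutes with $F$ and stabilizes $\bB$ and $\bT$. Fix $s\in\bT^*$ with $Ws$ stable under $F$, and assume that some element of the coset $W\tau$ sends $s$ to $s^{-1}$. These elements form a coset $W_s\sigma$, where $\sigma$ is the unique one preserving $\Phi_s^+$. By uniqueness, $\sigma^2=1$ and $\sigma$ commutes with $\gamma=w_1F$. Let $\cI_s$ and $\mu_\sigma$ be the set $\cI$ and the character attached to $(W_s,\sigma,\gamma)$.

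\begin{theorem}\label{DL}
We have $\ep_\tau(\rho_s)=\pm1$, and for all $w\in W_s$,
\[
\ep_\tau(R_{ww_1}(s))=\ep_\tau(\rho_s)\,\mu_\sigma(w\gamma).
\]
\end{theorem}

The first assertion holds because $\bar\rho_s\circ\tau=\rho_{\tau(s)^{-1}}=\rho_s$. The second needs three lemmas.

Choose $m_0$ so divisible that $F^{m_0}$ is split, fixes all $\dot w$ and all elements of $Ws$, fixes each $\bT^{wF}$ pointwise, and equals $(wF)^{m_0}$ on $\bT$ for each $w$. For $j\geq1$ put
\[
m=jm_0,\qquad u=q^m,\qquad \phi=\tau F^m,\qquad K=\bG^\phi,\qquad \Gamma=\bG^{\phi^2}.
\]
Let $B$, $T$, $U$ be the intersections of $\bB$, $\bT$, $\bU$ with $\Gamma$. Each $s'\in Ws$ is a character of $T=B/U$. It factors through the norm to $\bT^{F^m}$, so it is trivial on the elements $\alpha^\vee(-1)$.

Let $I(s')$ be the space of functions $f:\Gamma\to\C$ with $f(yb)=f(y)s'(b)$ for $b\in B$. Let $M(s')$ be the subspace of left $K$-invariant functions. Define
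\[
(T_wf)(y)=u^{-l(w)}\sum_{y'U\subset yU\dot wU}f(y'),\qquad (\cF f)(y)=f(F^{-1}y).
\]
These operators map $I(s')$ to $I(ws')$ and $I(Fs')$ respectively, and preserve $K$-invariance. We have $\cF T_w=T_{F(w)}\cF$, and $T_wT_{w'}=T_{ww'}$ when lengths add. For a simple reflection $r$, the usual quadratic relation on $I(s')$ reads
\begin{equation}\label{Quad}
(T_r-u)(T_r+u^{-1})=0\ \text{ if }r\in W_{s'},\qquad T_r^2=1\ \text{ if }r\notin W_{s'}.
\end{equation}

An {\em exponential sum} is a function of $j\geq1$ of the form $\sum_i c_i\beta_i^{\,j}$, a finite sum with $\beta_i\in\C^\times$. The functions $j\mapsto\beta^j$ are linearly independent. Hence the {\em value at $0$}, namely $\sum_i c_i$, is well defined and respects sums and products.

\begin{lemma}\label{Count}
If $wF$ fixes $s$, then $\tr(T_w\cF,M(s))$ is an exponential sum in $j$ whose value at $0$ is $\ep_\tau(R_w(s))$.
\end{lemma}

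\begin{proof}
Let $\theta$ be the character of $\bT^{wF}$ given by $s$, and let
\[
Y=\{y\bU\in\bG/\bU: y^{-1}F(y)\in\bU\dot w\bU\}.
\]
The group $\bG^F\times\bT^{wF}$ acts on $Y$ and commutes with $\phi^2=F^{2m}$. Put
\[
C(j)=\frac1{|\bG^F||\bT^{wF}|}\sum_{g\in\bG^F}\sum_{h\in\bT^{wF}}\theta(h)\,
\#\{y\bU\in Y: g\tau(g)\phi^2(y)\bU=yh\bU\}.
\]
Apply the Grothendieck trace formula, and decompose $H^*_c(Y)$ into generalized eigenspaces of $F^{2m_0}$. This shows that $C$ is an exponential sum, whose value at $0$ is obtained by replacing each cardinality by the Lefschetz number of $(g\tau(g),h^{-1})$. That value is $\ep_\tau(R_w(s))$. Conventions on left and right actions do not matter here, since $\ep_\tau$ has the same value on a virtual character and on its complex conjugate.

For $a\in\bG$, we have $a\phi(a)^{-1}\in\bG^F$ if and only if $a^{-1}F(a)\in K$. By Lang's theorem, the set of such $a$ maps onto $\bG^F$ by $g=a\phi(a)^{-1}$ with fibers of size $|K|$, and onto $K$ by $k=a^{-1}F(a)$ with fibers of size $|\bG^F|$. Also $g\tau(g)=g\phi(g)=a\phi^2(a)^{-1}$. Replacing $y$ by $ay$, we may therefore replace the average over $g$ by the average over $k\in K$ of
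\[
\#\{y\bU:\ \phi^2(y)\bU=yh\bU,\ \ y^{-1}kF(y)\in\bU\dot w\bU\}.
\]
Given $c\in T$, choose $b\in\bT$ with $c=b\cdot(wF)(b)^{-1}$. The norm of $c$ in $\bT^{wF}$ is $h^{-1}$, where $h=b^{-1}\phi^2(b)$, so $\theta(h)=s(c)^{-1}$. The norm map is surjective, and the cosets with $\phi^2(y)\bU=yh\bU$ are the $y_0b\bU$ with $y_0\in\Gamma/U$. Thus
\[
C(j)=\frac1{|K||T|}\sum_{k\in K}\sum_{c\in T}s(c)^{-1}\,\#\{y_0\in\Gamma/U: y_0^{-1}kF(y_0)\in Uc\dot wU\}.
\]
Reading off diagonal entries in a basis of $I(s)$ indexed by $\Gamma/B$, we see that this is $u^{l(w)}|K|^{-1}\sum_k\tr(kT_w\cF,I(s))$, which is $u^{l(w)}\tr(T_w\cF,M(s))$. As $u^{-l(w)}$ is an exponential sum with value $1$ at $0$, the lemma follows.
\end{proof}

Call $d\in W$ {\em $s$-reduced} if $d\Phi_s^+\subset\Phi^+$. Then $d^{-1}$ is $ds$-reduced. The next lemma is standard (compare \cite{HL80}).

\begin{lemma}\label{Hecke}
\begin{enumerate}
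\item[(a)] If $d$ is $s$-reduced and $w\in W$, then $T_wT_d=T_{wd}$ on $I(s)$, and $T_dT_w=T_{dw}$ on $I(w^{-1}s)$.
\item[(b)] If $t$ is a simple reflection of $W_s$, there is an $s$-reduced $d$ such that $r=dtd^{-1}$ is simple in $W$. On $I(s)$ we have $T_t=T_d^{-1}T_rT_d$.
\item[(c)] If $w\in W_s$ and $l_s(tw)>l_s(w)$, then $T_tT_w=T_{tw}$ on $I(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d$ is a simple reflection outside $W_s$, then (a) follows from \eqref{Quad}. In general write $d=d'r$ with $r$ simple and $l(d')<l(d)$. Then $r\notin W_s$ and $d'$ is $rs$-reduced, and (a) follows by induction.

Let $\beta$ be the root of $t$. If $\beta$ is not simple in $\Phi$, choose a simple root $\alpha$ with $\langle\beta,\alpha^\vee\rangle>0$. Then $\alpha\notin\Phi_s$, since otherwise $\alpha$ and $\beta$ would be distinct simple roots of $\Phi_s$. So the reflection in $\alpha$ is $s$-reduced and lowers the height of $\beta$. Induction gives $d$, and (a) gives the formula in (b).

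In (c) we have $w^{-1}\beta>0$, so $l(rdw)>l(dw)$. Hence $T_tT_w=T_{d^{-1}}T_rT_{dw}=T_{tw}$ by (a).
\end{proof}

For $w\in W_s$ put $A_w=u^{l_s(w)}T_w$, acting on $M(s)$.

\begin{lemma}\label{Lines}
There is a decomposition into lines $M(s)=\bigoplus_{x\in\cI_s}L_x(s)$ with the following properties.
\begin{enumerate}
\item[(a)] $\cF L_x(s)=L_{F(x)}(Fs)$, and $T_dL_x(s)=L_{dxd^{-1}}(ds)$ for every $s$-reduced $d$.
\item[(b)] For each simple reflection $t$ of $W_s$, the operator $A_t+1$ preserves the plane $L_x(s)\oplus L_{t\star x}(s)$. There it has rank one, and diagonal entries $n(t,x)$ and $n(t,t\star x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in\Gamma$, let $v\in W$ be the relative position of $y\bB$ and $\phi(y)\bB$, and call $x=v\tau$ the {\em type} of $y$. Then $x^2=1$. The map $y\bB\mapsto(y\bB,\phi(y)\bB)$ identifies $\Gamma/B$ with the fixed points of $(b,b')\mapsto(\phi b',\phi b)$ on $(\bG/\bB)^2$. Stabilizers in $\bG$ of pairs are connected. So by Lang's theorem, for each $x\in W\tau$ with $x^2=1$ the elements of type $x$ form one double coset $\cO_x=KyB$, and the image of $y^{-1}Ky\cap B$ in $T$ is $\bT^{v\phi}$.

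The group $\bT^{v\phi}$ consists of the elements $c\cdot v\phi(c)$ with $c\in T$, and $F^m$ fixes $s$. Hence $s$ is trivial on it exactly when $xs=s^{-1}$, that is, when $x\in\cI_s$. For these $x$, let $L_x(s)$ be the line of functions in $M(s)$ supported on $\cO_x$. This gives the decomposition, and the assertion on $\cF$.

Let $r$ be a simple reflection of $W$ with root $\alpha$ and minimal parabolic $\bP$, and put $P=\bP\cap\Gamma$. Let $y\in\Gamma$. The relative positions of points of the projective lines $y\bP/\bB$ and $\phi(y)\phi(\bP)/\bB$ form a double coset $\langle r\rangle v\langle\tau(r)\rangle$. Take $v$ of minimal length in it and put $x=v\tau$, so that $x^2=1$ and $x\alpha>0$. There are two cases.
\begin{itemize}
\item If $rx\ne xr$, just one pair of points has position $v$, and pairs differing from it in both entries have position $rv\tau(r)$. So $yP/B$ has one point of type $x$ and $u^2$ points of type $rxr$.
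\item If $rx=xr$, the pairs in position $v$ form the graph of an isomorphism of the two lines, and all other pairs have position $rv$. Composing with $\phi$ gives an $\F_u$-structure on $y\bP/\bB$. So $yP/B$ has $u+1$ points of type $x$ and $u^2-u$ points of type $rx$.
\end{itemize}

To prove (a), it suffices to treat $d=r\notin W_s$. Let $x\in\cI_s$. Functions in $T_rL_x(s)$ are supported on $\cO_x\cup\cO_{r\star x}$. If $rx=xr$, then $x\in\cI_{rs}$ and $rx\notin\cI_{rs}$, which gives the claim. If $rx\neq xr$ and $x\alpha>0$, each line has at most one point of type $x$. The value of $T_rf$ there involves only the other points of the line, so it is $0$ for $f\in L_x(s)$. Thus $T_rL_x(s)=L_{rxr}(rs)$. The case $x\alpha<0$ follows from this one because $T_r^2=1$.

For (b), by (a) and Lemma \ref{Hecke}(b) we may assume that $t=r$ is simple in $W$. Note here that an $s$-reduced element preserves the signs of roots in $\Phi_s$. Since $s\circ\alpha^\vee=1$, the character $s$ extends to a linear character $\hat s$ of $P$ which is trivial on $p$-elements, and hence on $\dot r$. Choose a line $yP/B$ whose points have types $x$ and $r\star x$, and let $S=y^{-1}Ky\cap P$. This group is transitive on the points of each type.

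We claim that $\hat s$ is trivial on $S$. It is trivial on the stabilizer in $S$ of any point, since both types lie in $\cI_s$. In the first case above, $S$ fixes a point. In the second, put $n=y^{-1}\phi(y)$. Then $S$ is the group of fixed points of $n\phi(\cdot)n^{-1}$ on the connected group $\bP\cap n\phi(\bP)n^{-1}$, which maps onto the reductive quotient of $\bP$. So the $p$-elements of $S$ generate a subgroup which is transitive on the $u+1$ points. The claim follows in both cases.

For $f\in L_x(s)\oplus L_{r\star x}(s)$, write $f(yg)=\hat s(g)f_0(gB)$ for $g\in P$. By the claim, $f\mapsto f_0$ identifies this plane with the functions on $P/B$ which are constant on each type. The operator $A_r+1$ replaces $f_0$ by the constant function $\sum_{b\in P/B}f_0(b)$. The numbers of points found above now give (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{DL}]
Let $\Psi=T_{w_1}\cF$ on $M(s)$. The element $w_1$ is $Fs$-reduced, so Lemmas \ref{Hecke} and \ref{Lines} give
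\[
\Psi L_x(s)=L_{\gamma x\gamma^{-1}}(s),\qquad \Psi A_t=A_{\gamma(t)}\Psi,\qquad A_w\Psi=u^{l_s(w)}T_{ww_1}\cF .
\]
By Lemma \ref{Count}, $N_w=\tr(A_w\Psi)$ is an exponential sum with value $\ep_\tau(R_{ww_1}(s))$ at $0$. Put $E=\sum_{w\in W_s}A_w$ and $Z=\tr(E\Psi)=\sum_wN_w$. By \eqref{Semisimple}, the value of $Z$ at $0$ is $|W_s|\ep_\tau(\rho_s)$, which is not zero.

Fix $j$ with $Z(j)\neq0$, so that $E\ne0$. By \eqref{Quad} and Lemma \ref{Hecke}, $A_tE=u^2E$ for all $t$. So there is a nonzero $e\in M(s)$ with $A_te=u^2e$ for all $t$. Write $e=\sum_xa_x$ with $a_x\in L_x(s)$. By Lemma \ref{Lines}(b), the image of $A_t+1$ on $L_x(s)\oplus L_{t\star x}(s)$ is a line different from both summands, and it contains $a_x+a_{t\star x}$. Since $\cI_s$ is connected, all $a_x$ are nonzero and $e$ is unique up to a scalar. Lemma \ref{Lines}(b) then shows that \eqref{LVformula} holds in the basis $(a_x)$.

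By uniqueness, $\Psi e=ce$ for some scalar $c$, and so $\Psi a_x=c\,a_{\gamma x\gamma^{-1}}$ for all $x$. Therefore $N_w(j)=cP_w(u)$, where $P_w$ is a polynomial independent of $j$ with $P_w(1)=\mu_\sigma(w\gamma)$. The image of $E$ is $\C e$, so also $Z(j)=c\,\Pi(u)$, where $\Pi(u)=\sum_{w\in W_s}u^{2l_s(w)}$. It follows that
\[
Z\cdot\big(\Pi(u)N_w-P_w(u)Z\big)=0
\]
for all $j\geq1$, whether or not $Z(j)=0$. Taking values at $0$ proves the theorem.
\end{proof}

\section{Automorphisms and unipotent characters}\label{AutSec}

Let $\bH$ and $\sigma=\sigma_{s,z}$ be as in Section \ref{JD}. Then $\bH$ is the direct product of its {\em blocks}, by which we mean the products of the simple factors in one $\langle F,\sigma\rangle$-orbit. Twisted indicators are multiplicative over blocks. A block containing the simple factor $\bH_1$ is of one of four kinds:
\begin{itemize}
\item[(I)] $\sigma$ acts trivially on it;
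\item[(II)] $\sigma$ acts on $\bH_1$ as a graph automorphism of order $2$;
\item[(III)] it consists of two $F$-orbits of factors, interchanged by $\sigma$;
\item[(IV)] it consists of one $F$-orbit of length $2e$, and $\sigma\bH_1=F^e\bH_1$.
\end{itemize}

In case (IV), let $\gamma_1$ be the diagram automorphism of $\bH_1$ induced by $F^e\sigma$. We claim that $\bH_1$ is classical and $\gamma_1^2=1$. As $\sigma$ comes from an element of $\bG^*$, both $\bH_1$ and $\sigma\bH_1$ come from one simple factor of $\bG^*$. The Dynkin diagram of a semisimple centralizer is a proper subdiagram of the extended diagram (see \cite{Bo05}). So $\bH_1$ is classical, and it is of type $A$ if that factor is exceptional. If $\bH_1$ is of type $D_4$, the factor is classical of rank at least $8$. The automorphisms of its root system are then signed permutations, which cannot induce triality. This proves the claim. In particular, the fixed point group of the block is the split group $\bH_1^{F^{2e}}$.

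A class function on $\bH^F$ is called {\em uniform} here if it is a real linear combination of unipotent Deligne--Lusztig characters.

\begin{proposition}\label{Unip}
\begin{enumerate}
\item[(a)] Let $\psi$ be a $\sigma$-real unipotent character of a block. Then $\ep_\sigma(\psi)=1$, except in the following cases, where $\ep_\sigma(\psi)=-1$:
\begin{enumerate}
\item[(i)] the block is of kind {\rm(I)} and type ${^2A_{n-1}}$, and the $2$-core of the partition labelling $\psi$ has size $k$ with $\lfloor k/2\rfloor$ odd;
\item[(ii)] the block is of kind {\rm(I)} and type ${^2E_6}$, and $\psi$ is one of the two characters in the Harish-Chandra series of type ${^2A_5}$;
\item[(iii)] the block is of kind {\rm(IV)} and type $B$, $C$, or $D$, and the symbol of $\psi$ has defect $D$ with $\lfloor(D+1)/4\rfloor$ odd.
\end{enumerate}
\item[(b)] There is a uniform function $f$ on $\bH^F$ such that $\langle f,\psi\rangle\,\ep_\sigma(\psi)>0$ for every $\sigma$-real unipotent character $\psi$.
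\end{enumerate}
\end{proposition}

\begin{proof}
Taking tensor products, we may assume $\bH$ is one block.

For kind (I), statement (a) is the known list of indicators of unipotent characters \cite{Lu02, Oh96, Ge03}; see also \cite{GM13}. For kind (III) we have $\bH^F=L\times L$ with $\sigma$ the swap, and $\ep_\sigma(\psi_1\otimes\psi_2)=\langle\psi_1,\bar\psi_2\rangle\geq0$.

Consider kind (II). In type $A$, all indicators twisted by the transpose-inverse map are $1$, by Gow \cite{Go83} for linear groups and by Thiem and Vinroot \cite{ThV} for unitary groups. On the adjoint group this map is $g\mapsto h\sigma(g)h^{-1}$ with $h\sigma(h)=1$. The substitution $g\mapsto gh$ shows that it gives the same indicators as $\sigma$.

In types $D$ and $E_6$, a $\sigma$-real unipotent character $\psi$ is rational and $\sigma$-invariant. Indeed, all unipotent characters are rational in type $D$, while in type $E_6$ all are $\sigma$-invariant and the real-valued ones are rational. If $\hat\psi$ extends $\psi$ to $\bH^F\rtimes\langle\sigma\rangle$, then $2\ep(\hat\psi)=\ep(\psi)+\ep_\sigma(\psi)$. So $\ep_\sigma(\psi)=\ep(\psi)$ if $\hat\psi$ is real-valued, and $\ep_\sigma(\psi)=-\ep(\psi)$ otherwise. Dudas and Malle \cite{DuMa} show that in these types $\hat\psi$ is rational, with two kinds of exception: the characters $\phi_{64,4}$ and $\phi_{64,13}$ of $E_6(q)$, where the field of values is $\Q(\sqrt q)$, and the two characters of ${^2E_6}(q)$ in (ii), where it is $\Q(\sqrt{-q})$. Thus $\hat\psi$ is non-real exactly when $\ep(\psi)=-1$, and always $\ep_\sigma(\psi)=1$.

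We can now prove (b) for kinds (I)--(III). The function $\sum_\psi\psi(1)\psi$ is the unipotent part of the regular character, so it is uniform \cite[7.5]{DL}. It serves as $f$ when no sign is negative. In cases (i) and (ii), each character with negative sign forms a one-element family, and so is itself uniform \cite[4.23]{Lu84}. We may therefore reverse the signs of their coefficients.

It remains to treat kind (IV). Indicators of this kind were studied by Kawanaka \cite{Ka91}; we obtain the values together with the function $f$. Replacing $F$ by $F^e$, we may assume $e=1$. The Weyl group is $W_1\times W_1$, the automorphism $\sigma$ is the swap, and $F$ acts as $\gamma=\sigma\cdot(\gamma_1,\gamma_1)$. The set $\cI$ consists of the $x_v=(v,v^{-1})\sigma$ with $v\in W_1$. None of these fixes a root up to sign, so $\mu_\sigma$ is a permutation character. The element $(w,1)\gamma$ sends $x_v$ to $x_{w\gamma_1(v)^{-1}}$, and it labels the Deligne--Lusztig character $R_w$ of $\bH_1^{F^2}$. Theorem \ref{DL}, with $s=1$ and $\tau=\sigma$, gives
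\[
\ep_\sigma(R_w)=\#\{v\in W_1: v\gamma_1(v)=w\}.
\]
For $E\in\Irr(W_1)$, the almost character $R_E=|W_1|^{-1}\sum_wE(w)R_w$ thus satisfies $\ep_\sigma(R_E)=\ep_{\gamma_1}(E)$. This is $1$ if $E$ is $\gamma_1$-invariant, and $0$ otherwise. To see this, note that all representations of Weyl groups are orthogonal, that $\gamma_1$ is trivial or conjugation by an involution in type $A$, and that $W_1\rtimes\langle\gamma_1\rangle$ is a Weyl group of type $B$ if $\gamma_1\neq1$ in type $D$.

For a one-element family, $R_E$ is irreducible and there is nothing more to prove. This covers type $A$ and the degenerate symbols of type $D$. Consider any other family. All its $E$ are $\gamma_1$-invariant. We use the following description from \cite[4.5, 4.6, 4.23]{Lu84}. Let $X$ be the set of entries occurring just once in the symbols of the family, and $N=|X|$. Put $N=2d+1$ and $\kappa=1$ in types $B$ and $C$, and $N=2d$ and $\kappa=2$ in type $D$. The characters of the family are the $\psi_M$ with $M\subset X$ and $|M|\equiv d\pmod 2$, where complementary subsets are identified in type $D$. The defect of $\psi_M$ is $|N-2|M||$. The subsets of size $d$ also label the characters $E_M$ of $W_1$ in the family. If $M_0$ labels the special one and $M^\#$ is the symmetric difference of $M$ and $M_0$, then
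\[
\langle\psi_M,R_{E_{M'}}\rangle=\kappa\,2^{-d}(-1)^{|M^\#\cap M'^\#|}.
\]

Let $f$ be the sum of the $R_E$ in the family, so that $\ep_\sigma(f)=\binom Nd/\kappa$. For $Y\subset X$ of size $2i$, the sum $\sum_{|M'|=d}(-1)^{|Y\cap M'|}$ depends only on $i$. Summing it over all such $Y$ gives $\binom Nd$ times the coefficient of $y^{2i}$ in $(1-y)^d(1+y)^{N-d}$. That coefficient is $(-1)^i\binom di$. Take $Y=M^\#$, and note that $i-|M^\#\cap M_0|=(|M|-d)/2$. We obtain
\[
\langle f,\psi_M\rangle=(-1)^{(|M|-d)/2}\,2^{-d}\binom di\binom Nd\Big/\binom N{2i},\qquad 2i=|M^\#|.
\]
None of these numbers is zero, and
\[
\sum_\psi|\langle f,\psi\rangle|=\frac1\kappa\,2^{-d}\binom Nd\sum_{i=0}^d\binom di=\ep_\sigma(f)=\sum_\psi\langle f,\psi\rangle\ep_\sigma(\psi).
\]
Hence $\ep_\sigma(\psi_M)$ is the sign of $\langle f,\psi_M\rangle$, which is $(-1)^{(|M|-d)/2}=(-1)^{\lfloor(D+1)/4\rfloor}$. This proves (a), and summing over the families proves (b).
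\end{proof}

\section{The indicator formula}\label{MainSec}

If $Z(\bG)$ is connected, Lang's theorem gives $t_0\in\bT^F$ with $\alpha(t_0)=-1$ for all simple roots $\alpha$. Then $t_0^2$ is central.

\begin{theorem}\label{Main}
Assume $Z(\bG)$ is connected. Let $\lambda=\hat z$ be a linear character of $\bG^F$ trivial on $[\bG,\bG]^F$, and let $\chi=\chi_{s,\psi}$. If $sz$ is not conjugate to $s^{-1}$, then $\ep^\lambda(\chi)=0$. Otherwise
\[
\ep^\lambda(\chi)=\lambda(t_0)\,\omega_\chi(t_0^2)\,\ep_\sigma(\psi),\qquad\text{where }\sigma=\sigma_{s,z}.
\]
Here $\ep_\sigma(\psi)=0$ unless $\psi$ is $\sigma$-real, in which case it is the product over the blocks of the signs in Proposition \ref{Unip}(a).
\end{theorem}

\begin{proof}
The first statement is part of \eqref{Reality}, so assume that $sz$ is conjugate to $s^{-1}$. Let $\pi:\bG\to\bA=\bG/[\bG,\bG]$ be the quotient map, and view $\lambda$ as a character of $\bA^F$. The group $\bG\times\bA$ has connected center, and it has the automorphism $\tau(g,a)=(g,\pi(g)a^{-1})$ with $\tau^2=1$. Since $(g,a)\tau(g,a)=(g^2,\pi(g))$, we have $\ep_\tau(f\otimes\lambda)=\ep^\lambda(f)$ for every class function $f$ on $\bG^F$.

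Replace $s$ by a conjugate in $\bT^*$. An element $v\tau$ inverts $(s,z)$ exactly when $v(sz)=s^{-1}$, and it acts on roots as $v$ does. So Theorem \ref{DL} for $\bG\times\bA$ gives
\[
\ep^\lambda(R_{ww_1}(s))=\ep^\lambda(\rho_s)\,\mu_\sigma(w\gamma)\qquad(w\in W_s),
\]
where $\sigma$ is the diagram automorphism underlying $\sigma_{s,z}$.

Now $W_s$ is the Weyl group of $\bH$. Let $R^{\bH}_w$ be the unipotent Deligne--Lusztig character which corresponds to $R_{ww_1}(s)$. Theorem \ref{DL} for $\bH$, with $\tau=\sigma$ and the trivial semisimple element, gives $\ep_\sigma(R_w^{\bH})=\mu_\sigma(w\gamma)$. Duality may replace $w\gamma$ by its inverse, but this has no effect since $\mu_\sigma$ is rational-valued.

Put $e(\psi)=\ep^\lambda(\chi_{s,\psi})/\ep^\lambda(\chi_{s,1})$. By (J1) and the two formulas just obtained,
\[
\sum_\psi\langle f,\psi\rangle\,e(\psi)=\sum_\psi\langle f,\psi\rangle\,\ep_\sigma(\psi)
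\]
for every uniform $f$. Take $f$ as in Proposition \ref{Unip}(b). The right side is then the sum of $|\langle f,\psi\rangle|$ over the $\sigma$-real $\psi$, and each of these terms is positive. By \eqref{Reality}, $e(\psi)=\pm1$ for these $\psi$ and $e(\psi)=0$ for all others. Equality therefore forces $e(\psi)=\ep_\sigma(\psi)$ for all $\psi$.

Since $\ep_\sigma(\St)=1$, we have shown that $\ep^\lambda(\chi)=\ep^\lambda(\chi_{s,\St})\ep_\sigma(\psi)$. We evaluate the first factor by Prasad's argument \cite{Pr98}. Let $\xi$ be a nondegenerate character of $\bU^F$. In the representation affording $\chi_{s,\St}$, the $\xi$-eigenspace is a line $\C v$. Conjugation by $t_0$ inverts $\xi$, so $t_0v$ spans the $\xi^{-1}$-eigenspace. Hence $(v,t_0v)\neq0$ for the form \eqref{Form}. But
\[
(v,t_0v)=\lambda(t_0)\,(t_0v,t_0^2v)=\lambda(t_0)\,\omega_\chi(t_0^2)\,(t_0v,v),
\]
and so $\ep^\lambda(\chi_{s,\St})=\lambda(t_0)\omega_\chi(t_0^2)$.
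\end{proof}

For arbitrary $\bG$, choose a regular embedding $\bG\subset\tG$. Thus $\tG$ has connected center and the same derived subgroup as $\bG$.

\begin{theorem}\label{General}
Let $\bG$ be any connected reductive group over $\F_q$, and let $\chi\in\Irr(\bG^F)$ lie under $\tilde\chi=\chi_{s,\psi}\in\Irr(\tG^F)$. Let $\Lambda$ be the set of $\hat z\in\Irr(\tG^F/\bG^F)$ such that $sz$ is conjugate to $s^{-1}$ and $\psi$ is $\sigma_{s,z}$-real. Then $\chi$ is real-valued if and only if $\Lambda$ is nonempty and the sign
\[
\hat z(t_0)\,\omega_{\tilde\chi}(t_0^2)\,\ep_{\sigma_{s,z}}(\psi)
\]
is the same for all $\hat z\in\Lambda$. In that case $\ep(\chi)$ is this sign.
\end{theorem}

\begin{proof}
The restriction of $\tilde\chi$ to $\bG^F$ is multiplicity free \cite{Lu88}. So it is a sum of $r$ conjugates of $\chi$, where $r$ is the order of the stabilizer of $\tilde\chi$ in $\Irr(\tG^F/\bG^F)$. By orthogonality,
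\[
r\,\ep(\chi)=\frac1{|\bG^F|}\sum_{g\in\bG^F}\tilde\chi(g^2)=\sum_{\lambda\in\Irr(\tG^F/\bG^F)}\ep^\lambda(\tilde\chi).
\]
The nonzero terms are those with $\lambda\in\Lambda$, and $\Lambda$ is empty or a coset of the stabilizer. Thus $\ep(\chi)$ is $0$ in the first case, and is the average of the displayed signs in the second, by Theorem \ref{Main}.
\end{proof}

For the unitary groups the formula takes a simple form.

\begin{corollary}\label{Unitary}
Let $\chi_{s,\psi}$ be a real-valued character of $\mathrm{GU}_n(q)$. Let $k_+$ and $k_-$ be the sizes of the $2$-cores of the partitions labelling $\psi$ on the eigenspaces of $s$ for $1$ and $-1$, where $k_-=0$ if $q$ is even. Then
\[
\ep(\chi_{s,\psi})=(-1)^{\lfloor(k_++k_-)/2\rfloor}.
\]
\end{corollary}

\begin{proof}
The automorphism $\sigma_{s,1}$ is trivial on the factors of $\bH$ for the eigenvalues $\pm1$, and it moves all other factors. So $\ep_\sigma(\psi)=(-1)^{\lfloor k_+/2\rfloor+\lfloor k_-/2\rfloor}$. Take $t_0=c\cdot\mathrm{diag}(1,-1,1,\dots)$ with $c^{q+1}=(-1)^{n-1}$, choosing $c=1$ if $n$ is odd or $q$ is even. In the remaining case, $t_0^2$ is a nonsquare in the center. The central character is dual to $\det s=(-1)^{k_-}$, and $n\equiv k_++k_-\pmod2$. So in all cases $\omega_\chi(t_0^2)=(-1)^{k_+k_-}$. Finally,
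\[
\lfloor k_+/2\rfloor+\lfloor k_-/2\rfloor+k_+k_-\equiv\lfloor(k_++k_-)/2\rfloor\pmod 2.\qedhere
\]
\end{proof}

Let $2\rho^\vee$ be the sum of the positive coroots, and let $z_{\bG}=(2\rho^\vee)(-1)\in Z(\bG)^F$. The next result applies to all isogeny types and all $\F_q$-forms in types $A_1$, $B_n$, $C_n$, $D_{2n}$, $G_2$, $F_4$, $E_7$, and $E_8$.

\begin{corollary}\label{MinusOne}
Suppose $\bG$ is simple and $w_0=-1$. Then every real-valued $\chi\in\Irr(\bG^F)$ satisfies $\ep(\chi)=\omega_\chi(z_{\bG})$.
\end{corollary}

\begin{proof}
Use the notation of Theorem \ref{General}, for any $\chi\in\Irr(\bG^F)$, and let $\widetilde\bT=\bT Z(\tG)$. The map $h\mapsto h\,w_0(h)$ on $\widetilde\bT$ has central values and is trivial on $\bT$. It thus defines a homomorphism $\nu:\tG\to Z(\tG)$ which is trivial on $\bG$. Put $\lambda_0=(\omega_{\tilde\chi}\circ\nu)^{-1}=\hat z_0$. Every character $\theta$ of a maximal torus which belongs to the series of $s$ satisfies $\theta\lambda_0=(\theta\circ w_0)^{-1}$. So $w_0(sz_0)=s^{-1}$.

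Hence $\sigma_0=\sigma_{s,z_0}$ is the opposition involution of the diagram of $\bH$. It stabilizes every simple factor. It is nontrivial on the factors of types $A_n$ ($n\geq2$) and $E_6$, and trivial on those of type $D_{2n}$. Graph automorphisms of simple groups fix all unipotent characters outside type $D_{2n}$ \cite[Theorem 2.5]{Ma08}, so $\sigma_0$ fixes $\psi$. By Proposition \ref{Unip}, $\ep_{\sigma_0}(\psi)$ is $1$ if $\psi$ is real-valued and $0$ otherwise.

Unipotent characters of classical factors are real-valued. Also $\bH$ has at most one exceptional factor, and every $\sigma_{s,z}$ fixes each unipotent character of that factor. So if $\Lambda$ is nonempty, then $\psi$ is real-valued and $\lambda_0\in\Lambda$.

Finally, $t_0\in(2\rho^\vee)(i)Z(\tG)$, where $i^2=-1$, and so $t_0\,w_0(t_0)^{-1}=z_{\bG}$. The sign attached to $\lambda_0$ is therefore $\omega_{\tilde\chi}(\nu(t_0)^{-1}t_0^2)=\omega_\chi(z_{\bG})$.
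\end{proof}

\section{The groups of type $E_7$, $E_6$, and ${^2E_6}$}\label{ExcSec}

We number the simple roots as in Bourbaki, and write $\alpha_0$ for the extra node of the extended diagram. For $q$ even, Corollary \ref{MinusOne} already shows that $E_7(q)$ has no character with indicator $-1$. The first assertion of the next theorem was predicted in \cite[Section 7]{TV}.

\begin{theorem}\label{E7}
Let $q$ be odd. A real-valued irreducible character $\chi$ of $E_7(q)_{\msc}$ has indicator $1$ if it is trivial on the center, and $-1$ otherwise. In particular, the simple group $E_7(q)$ has no character with indicator $-1$.

If $\chi$ lies under $\tilde\chi=\chi_{s,\psi}$, then $\chi$ is real-valued if and only if $\psi$ is real-valued and one of the following holds:
\begin{itemize}
\item $\tilde\chi$ restricts irreducibly;
\item $\tilde\chi$ restricts reducibly, $q\equiv1\pmod4$, and the cuspidal support of $\psi$ has no factor of type ${^2A_5}$;
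\item $\tilde\chi$ restricts reducibly, $q\equiv3\pmod4$, and the cuspidal support of $\psi$ has a factor of type ${^2A_5}$.
\end{itemize}
\end{theorem}

\begin{proof}
The element $z_{\bG}$ generates the center, so the first part is Corollary \ref{MinusOne}. By the proof of that corollary, $\Lambda$ is nonempty exactly when $\psi$ is real-valued. Assume this holds. If $\tilde\chi$ restricts irreducibly, then $|\Lambda|=1$ and $\chi$ is real-valued.

Otherwise $\Lambda=\{\lambda_0,\lambda_0\eta\}$, where $\eta$ is the nontrivial character of $\tG^F/\bG^FZ(\tG)^F$. The automorphism attached to $\lambda_0\eta$ is $\sigma_0a$, where $a$ generates the component group of the centralizer of the image of $s$ in $\bG^*$. By Theorem \ref{General}, $\chi$ is real-valued if and only if $\ep_{\sigma_0a}(\psi)=\eta(t_0)$. We have $\eta(t_0)=1$ exactly when $(2\rho^\vee)(i)$ is $F$-fixed, that is, when $q\equiv1\pmod 4$.

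By \cite[Proposition 3.14]{Bo05}, we may take the diagram of $\bH$ to be a proper subdiagram of the extended diagram, with $a$ acting by the nontrivial symmetry of the latter. Components moved by $a$ are of type $A$, so their blocks contribute the sign $1$. A component stable under $a$ has type $A_1$, $A_2$, $A_3$, $A_5$, $A_7$, $D_4$, or $E_6$. The automorphism $\sigma_0a$ is nontrivial on $A_2=\{\alpha_2,\alpha_4\}$, and trivial on $A_3$, $A_5$, $A_7$, and $E_6$. Partitions of $4$, $6$, and $8$ have $2$-cores of size $0$ or $6$. A component which can support a factor ${^2A_5}$ has rank at least $5$, and so is stable under $a$. By Proposition \ref{Unip}, we conclude that $\ep_{\sigma_0a}(\psi)=-1$ exactly when the cuspidal support of $\psi$ has such a factor.
\end{proof}

\begin{theorem}\label{E6}
The adjoint, simply connected, and simple groups $E_6(q)$ have no irreducible character with indicator $-1$. Each of the adjoint, simply connected, and simple groups ${^2E_6}(q)$ has exactly $q+1$ such characters if $q$ is even, and $q+2$ if $q$ is odd. They are listed in Table \ref{Tab}.
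\end{theorem}

\begin{proof}
First let $\bG$ be adjoint. Then $t_0^2=1$, so $\ep(\chi_{s,\psi})=\ep_\sigma(\psi)$ for real $s$, where $\sigma=\sigma_{s,1}$. Blocks of kind (IV) have type $A$. So a negative sign requires a factor of type ${^2A_n}$ with $n\geq2$, or of type ${^2E_6}$, on which $\sigma$ is trivial.

The group $\bG^*$ is simply connected, so the class of $s$ corresponds to a unique point $y$ of the closed fundamental alcove. The walls through $y$ form a proper subset $J$ of the extended diagram, and $J$ is the diagram of $\bH$. Let $\delta=-w_0$, which fixes $\alpha_0,\alpha_2,\alpha_4$ and interchanges the other two arms. The class of $s^{-1}$ corresponds to $\delta y$. Hence $s$ is real exactly when $\delta y=y$. In that case $w_0$ inverts $s$, and $\sigma$ acts on $J$ as $-w_J\delta$, where $w_J$ is the longest element for $J$.

Thus a component on which $\sigma$ is trivial is $\delta$-stable, and $\delta$ acts on it as its opposition involution. Among the types in question this leaves
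\[
A_3=\{\alpha_3,\alpha_4,\alpha_5\},\qquad A_5=\{\alpha_1,\alpha_3,\alpha_4,\alpha_5,\alpha_6\},\qquad E_6=\{\alpha_1,\dots,\alpha_6\}.
\]
All partitions of $4$ have empty $2$-core, so $A_3$ gives no negative sign. The component $E_6$ means $s=1$, and gives the two unipotent characters of Proposition \ref{Unip}(a)(ii) in the twisted case.

If $A_5$ is a component, then $y$ is a nonzero multiple of the highest coroot $\tilde\alpha^\vee$. So $s$ is conjugate to $\tilde\alpha^\vee(c)$ with $c\ne1$, and $c$ is determined up to inversion. The class is $F^*$-stable exactly when $c^q=c^{\pm1}$. We may then take $s$ in the root subgroup $\mathrm{SL}_2(q)$, where it is real. This subgroup centralizes $\mathrm{SL}_6(q)$ in the split case and $\mathrm{SU}_6(q)$ in the twisted case. So the split case has no negative sign. In the twisted case the sign is negative exactly when $\psi$ is the cuspidal character, with partition $(3,2,1)$, on the factor ${^2A_5}$. Each class with $c\neq\pm1$ gives one character. If $q$ is odd, then $c=-1$ has centralizer of type ${^2A_5}A_1$ and gives two. Counting the classes gives the totals stated, and the degrees follow from \cite[Section 13.9]{Ca85} and the degree formula for the Jordan decomposition.

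The simple group $S$ has index $1$ or $3$ in $\bG^F$, and we may assume the index is $3$. For $\chi\in\Irr(\bG^F)$ we have
\[
\ep(\chi|_S)=\sum_{\lambda\in\Irr(\bG^F/S)}\ep^\lambda(\chi)=\sum_{\lambda\in\Irr(\bG^F/S)}\ep(\lambda^2\chi).
\]
So a character of $S$ with indicator $-1$ lies under one of those just found. On a $27$-dimensional module for $\bG^*$, each $\tilde\alpha^\vee(c)$ has the eigenvalue $1$ with multiplicity at least $15$. Hence $z\tilde\alpha^\vee(c)$ is not conjugate to any $\tilde\alpha^\vee(c')$ when $z\neq1$ is central. By (J2), the characters found restrict to distinct irreducible characters of $S$, which then have indicator $-1$. Finally, the simply connected group has center of odd order, so its real-valued irreducible characters are those of $S$.
\end{proof}

\section{The simple groups of Lie type}\label{SimpleSec}

Kim, Trefethen, and Vinroot \cite{KTV} proved that a finite simple orthogonal group has no character with indicator $-1$, except possibly for $\mathrm{P}\Omega^-_{4m+2}(q)$ with $q\equiv3\pmod 4$. We decide that case as part of the following classification. The linear groups are already covered by Turull's work \cite{Tu01}, and we include a short proof for them.

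\begin{theorem}\label{Simple}
A finite simple group of Lie type has an irreducible character with indicator $-1$ if and only if it is isomorphic to one of the following:
\begin{itemize}
\item $\mathrm{PSL}_n(q)$ with $n\geq6$, $n\equiv2\pmod4$, and $q\equiv3\pmod4$;
\item $\mathrm{PSU}_n(q)$ with $n=3$ or $n\geq5$;
\item $\mathrm{P}\Omega^-_{4m+2}(q)$ with $m\geq1$ and $q\equiv3\pmod4$, where $m=1$ gives $\mathrm{PSU}_4(q)$;
\item ${^2E_6}(q)$, or ${^2F_4}(q^2)$ with $q^2>2$.
\end{itemize}
\end{theorem}

\begin{proof}
The Suzuki, Ree, and Tits groups are treated in \cite{TV}. Corollary \ref{MinusOne}, Theorem \ref{E6}, and \cite{KTV} leave only the linear groups with $n\geq3$, the unitary groups with $n\neq4$, and the groups in the third item. The unitary groups with $n\ne4$ have a unipotent character with $2$-core of size $3$ or $6$, and it has indicator $-1$.

For $\mathrm{PSL}_n(q)$, take $\tG=\mathrm{GL}_n$. The characters of the simple group lie under the $\chi_{s,\psi}$ with $\det s=1$, and these have trivial central character. If $\hat z\in\Lambda$, then $z\in\F_q^\times$ satisfies $z^n=1$, and $\ep_\sigma(\psi)=1$. With $t_0=\mathrm{diag}(1,-1,1,\dots)$, the sign attached to $\hat z$ is $\hat z(t_0)$. It is $-1$ exactly when $\lfloor n/2\rfloor$ is odd and $z$ is a nonsquare. Together with $z^n=1$, this forces $n\equiv2$ and $q\equiv3\pmod4$.

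From now on assume $q\equiv3\pmod4$. Fix $i,x\in\F_{q^2}$ with $i^2=-1$ and $x^{q+1}=-1$, and note that $x^4\neq1$.

If $n\geq6$ and $n\equiv2\pmod 4$, let $s\in\mathrm{SL}_n(q)$ have eigenvalues $i$ and $-i$ once each, and $x$ and $-x^{-1}$ each $(n-2)/2$ times. The only $z$ for which $sz$ is conjugate to $s^{-1}$ is $z=-1$. So the constituent of $\chi_{s,1}$ on $\mathrm{SL}_n(q)$ has indicator $-1$.

For $\mathrm{PSU}_4(q)$, let $s\in\mathrm{SU}_4(q)$ have eigenvalues $1,i,\zeta,-\zeta$, where $\zeta^2=i$. The only $z$ for which $sz$ is conjugate to $s^{-1}$ is $z=-i$. Take $t_0$ as in the proof of Corollary \ref{Unitary}. Then $\det t_0=(c^2)^2$, where $c^2$ is a nonsquare in the cyclic group of order $q+1$. Since $\hat z$ has order $4$, we get $\hat z(t_0)=-1$. So $\chi_{s,1}$ gives a character of $\mathrm{PSU}_4(q)$ with indicator $-1$.

Finally, let $n=2m+1\geq5$ and $\bG^F=\mathrm{Spin}^-_{2n}(q)$. Define $s_0\in\mathrm{SO}^-_{2n}(q)$ as follows. If $q\equiv7\pmod8$, let $k=n$ and let $s_0$ be the scalar $i$ in $\mathrm{GU}_n(q)$. If $q\equiv3\pmod8$, let $k=n-2$ and
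\[
s_0=(i,x)\in\mathrm{GU}_k(q)\times\mathrm{GL}_1(q^2)\subset\mathrm{SO}^-_{2k}(q)\times\mathrm{SO}^+_4(q).
\]
The scalar $i$ has trivial spinor norm exactly when $8$ divides $q+1$, and $x$ has spinor norm $x^{q+1}=-1$, a nonsquare. So $s_0\in\Omega^-_{2n}(q)$ in both cases. The characters in the series of its image $\bar s\in\bG^{*F^*}$ are therefore trivial on the center of $\bG^F$.

As $n$ is odd and $s_0$ has no eigenvalue $\pm1$, it is not conjugate to $s_0^{-1}$ in $\mathrm{SO}_{2n}$. Its torus coordinates are $(i,\dots,i)$ or $(i,\dots,i,x,-x^{-1})$. So it is conjugate to $-s_0^{-1}$ by an element which centralizes the factor $\mathrm{GU}_k$. It follows that $s_0$ is not conjugate to $-s_0$, and that $C_{\bG^*}(\bar s)$ is connected. For a lift $s$ of $\bar s$ to the dual of $\tG$, there is thus just one $z$ to consider in Theorem \ref{General}. Moreover $\sigma_{s,z}$ is trivial on $\bH$, which has type ${^2A_{k-1}}$. The indicators in this series are therefore $\ep(\psi)$ times a sign independent of $\psi$. Since $k\geq3$ is odd, $2$-cores of sizes $1$ and $3$ both occur, and so both signs occur.
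\end{proof}

\section{Remarks}\label{RemSec}

Corollary \ref{MinusOne} recovers the absence of indicator $-1$ in $F_4(q)$, $E_7(q)_{\ad}$, and $E_8(q)$ without the character degree sums of \cite{TV}. Our arguments do rely on the known indicators of unipotent characters, and on the results cited for graph automorphisms in Proposition \ref{Unip}. The Suzuki and Ree groups do not arise from Frobenius maps, and for them we use \cite{TV}. We have not considered exceptional covering groups, or Schur indices over $\Q$.

Two small cases serve as checks. Theorem \ref{E6} gives three characters of ${^2E_6}(2)$ with indicator $-1$, which is the number recorded in \cite[Section 7]{TV}. The character of $\mathrm{PSU}_4(3)$ constructed in the proof of Theorem \ref{Simple} has degree $560$. The real-valued irreducible characters of that group have degree sum $3956$, and the group has $2836=3956-2\cdot560$ elements of square $1$.

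\appendix
\section{Table}
\setcounter{table}{0}\renewcommand{\thetable}{A.\arabic{table}}

In Table \ref{Tab} we write $\Phi_n$ for the $n$th cyclotomic polynomial evaluated at $q$, and
\[
d=q^4\Phi_1^3\Phi_3^2\Phi_4^2\Phi_8\Phi_{12},\qquad e=\Phi_6\Phi_{18}.
\]
In the first row $\psi$ lies in the Harish-Chandra series of type ${^2A_5}$. In the other rows $\psi$ is cuspidal on the factor ${^2A_5}$. The last two columns give the number of characters of each degree listed.

\begin{table}[h!]
\caption{Characters of ${^2E_6}(q)$ with indicator $-1$}\label{Tab}
\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
Centralizer of $s$ & Degrees & $q$ even & $q$ odd\\ \hline
${^2E_6}(q)$ & $d,\ \ q^9d$ & $1$ & $1$\\ \hline
${^2A_5}(q).A_1(q)$ & $ed,\ \ qed$ & $0$ & $1$\\ \hline
${^2A_5}(q).(q-1)$ & $(q+1)ed$ & $(q-2)/2$ & $(q-3)/2$\\ \hline
${^2A_5}(q).(q+1)$ & $(q-1)ed$ & $q/2$ & $(q-1)/2$\\ \hline
\end{tabular}
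\end{center}
\end{table}

\end{document}
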